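\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{cited}{Theorem}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}
\title{Anticyclotomic non-vanishing of central critical Rankin--Selberg $L$-values of arbitrary degree}
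\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an imaginary quadratic field, $p$ a prime inert in $M$, and $M_\infty$ the anticyclotomic $\Z_p$-extension of $M$. Let $F$ be a totally real field, of any degree, in which $p$ splits completely, and $E$ a modular elliptic curve over $F$ with multiplicative reduction above $p$. Under the necessary sign conditions and a genericity hypothesis, we prove that $L(E/FM,\xi,1)\neq0$ for all but finitely many finite order characters $\xi$ of $\Gal(M_\infty/M)$. Hence $E(FM_\infty)$ is finitely generated. For $F=\Q$ this is a case of Mazur's conjecture, proved by Vatsal and Cornut using ergodic theory. Our proof instead passes from one $p$-adic $L$-function to another, changing the prime each time.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $M\subset\C$ be an imaginary quadratic field, $F$ a totally real field of degree $d$, and $L=FM$. Let $E$ be a modular elliptic curve over $F$, and write $w(E/\cdot)$ for its global and local root numbers. We fix a prime $p$ and make three standing assumptions:
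\[\tag{inert} p\text{ is inert in }M\text{ and splits completely in }F;\]
\[\tag{mult} E\text{ has multiplicative reduction at every prime above }p;\]
\[\tag{sign} w(E/L)=(-1)^d.\]
Let $M_\infty$ be the anticyclotomic $\Z_p$-extension of $M$ and $\Gamma=\Gal(M_\infty/M)$. For a Hecke character $\chi$ of $M$, let $L(E/L,\chi,s)$ be the Rankin--Selberg $L$-function of $E$ twisted by $\chi\circ N_{L/M}$. It has degree $4d$ over $\Q$. Given the first two assumptions, (sign) says that this $L$-function has root number $+1$ when $\chi$ is a finite order character of $\Gamma$ ramified at $p$.

For $F=\Q$, Mazur \cite{Ma} predicted that, with finitely many exceptions, central values in the anticyclotomic tower vanish only when the root number forces it. This was proved by Greenberg and Rohrlich for curves with complex multiplication by $M$ (\cite{Gr}, \cite{Ro}), and by Vatsal and Cornut in the remaining cases (\cite{Va}, \cite{Co}, \cite{CV}). For $d>1$ the same question concerns the $d$-dimensional abelian variety $\Res_{F/\Q}E$. Our aim is to answer it, for every $d$, in the following two situations:
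\begin{enumerate}
\item[(A)] the $d$ Galois conjugates of $E$ are pairwise non-isogenous over $\bar\Q$;
\item[(B)] $E$ is defined over $\Q$, $w(E/M)=-1$, $d\geq2$, and the Galois closure of $F$ has group $S_d$.
\end{enumerate}
In both we prove (Main Theorem, Section \ref{sec:main}) that
\[
L(E/L,\xi,1)\neq0\quad\text{for all but finitely many finite order characters }\xi\text{ of }\Gamma,
\]
and that $E(FM_\infty)$ is finitely generated. No non-vanishing is assumed at any layer of the tower. In case (B), modularity over $F$ is automatic by \cite{Di}. For example, let $E/\Q$ have conductor $21$, let $M=\Q(i)$ and $p=7$. Then $E(FM_\infty)$ is finitely generated for every totally real $S_d$-field $F$ in which $7$ splits completely and $3$ is unramified.

The results of Cornut--Vatsal over totally real fields, and their extension in \cite{AN}, do not give this. The anticyclotomic extension of $L$ has group $\Z_p^d$, and $FM_\infty$ is its diagonal $\Z_p$-quotient. Those papers treat a tower ramified at one prime of $F$, or find non-vanishing twists somewhere in a tower of several variables. But a non-zero power series in $d$ variables can vanish on the diagonal. Averaging is also far out of reach: there are about $p^n$ characters $\xi$ of conductor $p^n$, and the $L$-functions have conductor about $p^{4dn}$. We know of no earlier result of this kind for curves without complex multiplication, at a prime of ordinary or multiplicative reduction, with $d$ unbounded.

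Here is the idea. Suppose that infinitely many of the values vanish. Let $\eta$ be an unramified Hecke character of infinite order whose $p$-adic avatar factors through $\Gamma$.

First, the $p$-adic $L$-function of a definite quaternion algebra vanishes identically on $\Gamma$. Its moments are Taylor coefficients, at a CM point, of a differential form on a product of $d$ Drinfeld half planes. By $p$-adic uniformization this form lives on an indefinite quaternionic Shimura variety, where the same coefficients compute the values $L(E/L,\eta^m,1)$. So all of these vanish (Section \ref{sec:inert}).

Second, the characters $\eta^m$ accumulate $\ell$-adically for \emph{every} prime $\ell$. When $\ell$ splits in $M$, the same Taylor coefficients are the moments of a Serre--Tate measure, which also interpolates characters ramified at $\ell$. The vanishing therefore spreads to twists of conductor $\ell$, and by induction to twists ramified at many primes (Section \ref{sec:ST}).

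Third, we now have enough twists to choose one whose Selmer group, at an auxiliary prime $r$, is zero (Section \ref{sec:selmer}). This contradicts a theorem of Wan.

The measure at split primes is the quaternionic version of the one constructed by Brako\v cevi\'c \cite{Br}, which goes back to an idea of Mori \cite{Mo}; see also \cite{BDP}. What we need from \cite{Br} is the observation that translation by a root of unity in the Serre--Tate coordinate is a unipotent Hecke operator, since this gives the interpolation at ramified characters. The measure at the inert prime is that of Bertolini--Darmon \cite{BD}. Its relation to Teitelbaum's Poisson transform \cite{Te} appears in \cite{BDIS}, and its version for several primes in \cite{FG}. For $F=\Q$, Franc \cite{Fr} compared rigid analytic and complex derivatives at CM points. We compare all three kinds of expansion at once, by a uniqueness property of coordinates (Lemma \ref{coords}). Passing between characters of finite and infinite order through a $p$-adic $L$-function goes back to Greenberg \cite{Gr}. Lowering a Selmer rank by twisting is a method of Mazur and Rubin (\cite{MR1}, \cite{MR2}).

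Wan's theorem \cite{Wan}, which extends one of Skinner--Urban \cite{SU}, is quoted from a preprint. It is stated in Section \ref{sec:main} and used only there. All other results used in the proofs are published. The cases that the method does not reach are listed in Remark \ref{final}.

\tableofcontents

\section{Hecke characters and toric periods}\label{sec:char}

\subsection{Hecke characters}
For each prime $q$ we fix an isomorphism $\iota_q:\C\cong\C_q$, which we usually omit from the notation. A \emph{character of type} $n$ is a character $\chi$ of $\A_M^\times/M^\times\A_\Q^\times$ with $\chi_\infty(z)=(z/\bar z)^n$. Its $q$-adic avatar is
\[\widehat\chi_q(x)=\chi(x^{(\infty)})\,\iota_q(x_q/\bar x_q)^n.\]
We call $\chi$ \emph{admissible} if it is trivial on $M_q^\times$ for every prime $q$ that does not split in $M$, including $p$. Let $h_M$ be the class number of $M$.

\begin{lemma}\label{chars}
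\begin{enumerate}
\item There is an everywhere unramified admissible character $\eta$, of some type $k\geq1$, such that $\widehat\eta_p$ factors through $\Gamma$.
\item Let $r\nmid kh_M$ be a prime, and let $\ell\equiv1\pmod r$ be a prime split in $M$. Let $\tau$ be the $\ell$-adic Teichm\"uller character. Then some power $\nu_\ell=(\tau\circ\widehat\eta_\ell)^e$, $e\geq1$, has order $r$. It is admissible, and is ramified exactly at the two primes above $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are unramified characters of type $|\mathcal O_M^\times|$. The $p$-adic avatar of such a character factors through the ring class group of conductor $p^\infty$, whose quotient by its finite torsion subgroup is $\Gamma$. Take for $\eta$ a sufficiently divisible even power. It is admissible because $M_q^\times/\Q_q^\times\mathcal O_{M_q}^\times$ has order at most $2$ for non-split $q$.

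On the units at a prime above $\ell$, the finite order character $\tau\circ\widehat\eta_\ell$ is $\tau^{\pm k}$. Its order is therefore divisible by $r$. A power of order $r$ is admissible and unramified outside $\ell$. It is ramified somewhere because $r\nmid h_M$, and then at both primes above $\ell$ because it is trivial on $\A_\Q^\times$.
\end{proof}
We fix $\eta$ and $k$ from now on.

\subsection{Toric periods}
Let $\pi$ be the automorphic representation of $\mathrm{PGL}_2(\A_F)$ attached to $E$, and let $T$ be the $F$-torus $L^\times/F^\times$. Write $T(\A_F)=T_\infty\times T_p\times T^p$, where $T^p$ collects the finite places not above $p$. Both $T_\infty$ and $T_p$ are compact. Characters of any type are regarded as characters of $T(F)\backslash T(\A_F)$ through $N_{L/M}$.

\begin{cited}[Waldspurger \cite{Wa}, Tunnell \cite{Tu}, Saito \cite{Sa}]
Let $C\supset L$ be a quaternion algebra over $F$ to which $\pi$ has a Jacquet--Langlands transfer $\pi^C$. The spaces $\Hom_{T(F_v)}(\pi_v^C\otimes\chi_v,\C)$ have dimension at most one. The period
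\[\mathbf f\mapsto\int_{T(F)\backslash T(\A_F)}\mathbf f(t)\chi(t)\,dt\]
is non-zero on $\pi^C$ if and only if all these spaces are non-zero and $L(E/L,\chi,1)\neq0$. The local space is non-zero if $v$ splits in $L$. If $v$ is finite and non-split and $\chi_v=1$, it is non-zero exactly when $w(E/L_v)$ equals the Hasse invariant $\pm1$ of $C_v$.
\end{cited}

Let $S$ be the set of non-split finite places $v\nmid p$ with $w(E/L_v)=-1$. These are places of bad reduction. For $v\mid p$ the curve has split multiplicative reduction over $L_v$, so $w(E/L_v)=-1$. Each infinite place also contributes $-1$. Hence $w(E/L)=(-1)^{|S|}$, and (sign) says that $|S|+d$ is even. We can thus define two quaternion algebras over $F$:
\[
B\ \text{ ramified exactly at }S\cup\{v\mid\infty\},\qquad D\ \text{ ramified exactly at }S\cup\{v\mid p\}.
\]
Both contain $L$, and $\pi$ transfers to both. We identify them over $\A_F^{(p\infty)}$, write $G$ for their common unit group there, and write $\pi^p$ for the common component of $\pi^B$ and $\pi^D$ on $G$. The component of $\pi^D$ at $p$ is an unramified character, trivial on $T_p$.

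If $\chi$ is admissible of type $n\geq1$, all the local spaces for $(\pi^D,\chi)$ are non-zero. At the finite places this is the definition of $D$. At the infinite places it holds because the discrete series of weight two contains every non-trivial character of $\C^\times/\R^\times$, each exactly once.

\section{CM points on quaternionic Shimura varieties}\label{sec:cm}

\subsection{The two uniformizations}
Let $\mathfrak X=(\C\setminus\R)^d$. For small compact open subgroups $U\subset G$ we have smooth projective varieties
\[Sh_U(\C)=D^\times\backslash\bigl(\mathfrak X\times D_p^\times/\mathcal O_{D_p}^\times\times G/U\bigr)\]
with \'etale transition maps. The group $G$ acts on the right on $Sh=\varprojlim Sh_U$, and by pull-back on
\[\mathcal M=\varinjlim H^0(Sh_U,\Omega^d).\]
This is the space of holomorphic forms of parallel weight two on $D^\times$ with maximal level at $p$. By multiplicity one and strong multiplicity one, $\mathcal M$ contains exactly one copy of $\pi^p$, namely the one coming from $\pi^D$.

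Let $\mathcal H_p=\mathbb P^1(\C_p)\setminus\mathbb P^1(\Q_p)$ be the Drinfeld half plane. The group $B_p^\times\cong\GL_2(\Q_p)^d$ acts on $\mathcal H_p^d$, and on $\Z^d$ through the valuations of the determinants. By (inert), $\iota_p$ matches the infinite places of $F$ bijectively with the places above $p$, and $D$ is ramified at all the latter. These are the hypotheses of the following theorem.

\begin{cited}[Varshavsky {\cite[Section 5]{Var}}]
There are isomorphisms of rigid analytic spaces
\begin{equation}\label{unif}
(Sh_U\otimes_{\iota_p}\C_p)^{\mathrm{an}}\cong B^\times\backslash\bigl(\mathcal H_p^d\times\Z^d\times G/U\bigr),
\end{equation}
compatible with change of $U$ and with the action of $G$.
\end{cited}

\subsection{The CM point and its coordinates}
Fix an embedding $L\subset B$. Let $\Sigma$ be the set of the $d$ embeddings $L\to\C$ that are the identity on $M$. For $\sigma\in\Sigma$ put $\gamma_\sigma(t)=\sigma(t/\bar t)$. This character extends to $T_\infty$ and, through $\iota_p$, to $T_p$.

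The group $T_p$ acts simply transitively on $\mathbb P=\mathbb P^1(\Q_p)^d$; fix a base point $x_0\in\mathbb P$. On each factor $\mathcal H_p$ it has two fixed points. So there is a projective coordinate $w_\sigma$ on the factor indexed by $\sigma$ such that
\begin{equation}\label{wcoord}
w_\sigma(t^{-1}x)=\gamma_\sigma(t)\,w_\sigma(x)\quad(t\in T_p),\qquad w_\sigma(x_0)=1.
\end{equation}
Let $y\in Sh$ be the point $[w=0,\,0,\,1]$ of (\ref{unif}). Let $\Theta\subset L^\times$ be the group of elements that are units at $p$, viewed inside $G$. For $t\in\Theta$ we have $[w,0,1]\,t=[t^{-1}w,0,1]$. Thus $\Theta$ fixes $y$ and acts on the completed local ring $\C[[w_\sigma:\sigma\in\Sigma]]$ by $w_\sigma\mapsto\gamma_\sigma(t)w_\sigma$. By weak approximation, the $\gamma_\sigma$ are multiplicatively independent on $\Theta$. They remain so on the subgroup of norm one elements that are units at any given prime.

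\begin{lemma}\label{coords}
Let $\Theta'\subset\Theta$ be a subgroup on which the $\gamma_\sigma$ are multiplicatively independent. Any system of formal coordinates at $y$ consisting of eigenvectors of $\Theta'$ equals $(w_\sigma)$, up to order and non-zero scalars.
\end{lemma}
\begin{proof}
Distinct monomials in the $w_\sigma$ have distinct eigencharacters. So each eigenvector is a multiple of a monomial, and a coordinate must have degree one.
\end{proof}

\begin{lemma}\label{cmpoint}
The identification of $B$ with $D$ over $\A_F^{(p\infty)}$ and the isomorphism (\ref{unif}) can be chosen so that the following hold.
\begin{enumerate}
\item There is an embedding $L\subset D$ that agrees with $L\subset B$ over $\A_F^{(p\infty)}$.
\item In the complex uniformization $y=[z,1,1]$, where $z\in\mathfrak X$ is fixed by $L^\times$.
\item The disc coordinates $(z'_\sigma-z_\sigma)/(z'_\sigma-\bar z_\sigma)$ at $z$ agree formally with the $w_\sigma$ up to order and scalars. The CM type of $L$ defined by $z$ is induced from $M$.
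\end{enumerate}
\end{lemma}
\begin{proof}
Write $y=[z,h_p,h]$. Choose $t\in\Theta$ with $t/\bar t\notin F$. We have $yt=y$. By the description of the points of $Sh$ in \cite[2.1.10]{De}, there is $b\in D^\times$ that fixes $z$ and equals $hth^{-1}$ in $G$ modulo the centre. Writing a bar for the main involution, we get $b/\bar b=h(t/\bar t)h^{-1}$. As $t/\bar t$ generates $L$ over $F$, conjugation by $h$ carries $L$ onto the subfield $F(b)$ of $D$, whose unit group fixes $z$. Composing (\ref{unif}) with translation by $(h_p,h)$, and the identification with conjugation by $h$, gives (1) and (2).

Now $[z',1,1]\,t=[t^{-1}z',1,1]$ for $t\in\Theta$. So the disc coordinates are eigenvectors of $\Theta$, and Lemma \ref{coords} applies. Their eigencharacters are $t\mapsto\sigma'(t/\bar t)$, where $\sigma'$ runs through the CM type of $z$ or, depending on conventions, through its conjugate. These characters must be the $\gamma_\sigma$, and no $\gamma_\sigma^{-1}$ is among them. Hence $\sigma'$ runs through $\Sigma$.
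\end{proof}

\subsection{Taylor coefficients and central values}
For $\omega\in\mathcal M$ and $n\geq1$, let
\[a_n(\omega)=\text{the coefficient of }\Bigl(\prod_\sigma w_\sigma\Bigr)^{n-1}\bigwedge_\sigma dw_\sigma\text{ in the expansion of }\omega\text{ at }y.\]
Let $\chi$ be admissible of type $n$, and $\omega\in\pi^p\subset\mathcal M$. Choose a compact open subgroup $T_0\subset T^p$ that acts on $\omega$ by $\chi^{-1}$. Choose representatives $t_1,\dots,t_h\in T^p$ for the finite group
\begin{equation}\label{classgroup}
T(F)\backslash T(\A_F)/T_\infty T_pT_0,
\end{equation}
and set
\[P_\chi(\omega)=\frac1h\sum_{j=1}^h\chi(t_j)\,a_n(t_j\omega).\]

\begin{proposition}\label{period}
$P_\chi$ is a well defined element of $\Hom_{T^p}(\pi^p\otimes\chi,\C)$. It is non-zero if and only if $L(E/L,\chi,1)\neq0$.
\end{proposition}
\begin{proof}
For $g=(g_\infty,g^{(\infty)})\in(D\otimes\A_F)^\times$, pull $\omega$ back by $z'\mapsto[g_\infty z',g^{(\infty)}]$, and let $\mathbf f_n(g)$ be the coefficient $a_n$ of the result at $z$. By Lemma \ref{cmpoint}(3) this is a Taylor coefficient in the disc coordinates. So $\mathbf f_1$ is the automorphic form attached to $\omega$. Up to a non-zero constant, $\mathbf f_n$ is obtained from it by applying the Maass raising operator $n-1$ times at each infinite place (\cite[Proposition 17]{Za}).

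The group $T_\infty$ acts on $\mathbf f_n$ by $\prod\gamma_\sigma^{-n}=\chi_\infty^{-1}$. As $\omega$ varies, the $\mathbf f_n$ fill out the $\chi_\infty^{-1}$-eigenspace of $\pi^D$. The function $\mathbf f_n\chi$ on $T(\A_F)$ factors through (\ref{classgroup}), so $P_\chi(\omega)$ is the toric period of $\mathbf f_n$ for the measure of volume one. The local conditions in Waldspurger's theorem were checked in Section \ref{sec:char}.
\end{proof}

\section{Measure at the inert prime}\label{sec:inert}

\subsection{Construction of the measure}
By (mult), $\pi^B_p$ is a product of Steinberg representations twisted by an unramified character $\epsilon:B_p^\times\to\Z^d\to\{\pm1\}$, which is trivial on $T_p$. We realize it as the space of locally constant functions $\phi$ on $\mathbb P$, modulo the span of those that are independent of some variable. The action is $(g\phi)(x)=\epsilon(g)\phi(g^{-1}x)$. For $\varphi\in\pi^p$, the vector $\phi\otimes\varphi\in\pi^B$ is a function on $B^\times\backslash(B_p^\times\times G)$. Define a distribution $\mu_\varphi$ on $\mathbb P$ by
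\[\int\phi\,d\mu_\varphi=(\phi\otimes\varphi)(1).\]
Left invariance under $B^\times$ gives
\begin{equation}\label{equivariance}
\mu_{b\varphi}=\epsilon(b)\,b_*\mu_\varphi\qquad(b\in B^\times).
\end{equation}

Let $\phi_0$ be the characteristic function of $\Z_p^d$. Every compact open subset of $\mathbb P$ is a finite disjoint union of boxes $g\Z_p^d$, $g\in B_p^\times$, and such a box has measure $\pm(\phi_0\otimes\varphi)(g)$. Since $B$ is totally definite, $\phi_0\otimes\varphi$ takes finitely many values. So $\mu_\varphi$ is a bounded $\C_p$-valued measure. It kills every continuous function that is independent of one of the variables.

Choose $T_0$ fixing $\varphi$, and $t_j$ as in (\ref{classgroup}). We define a bounded measure $\mathscr L_\varphi$ on $\Gamma$ by
\[\mathscr L_\varphi(\xi)=\frac1h\sum_{j=1}^h\int_{T_p}\xi(t_jt)\,d\mu_{t_j\varphi}(tx_0),\]
where $T(\A_F)$ maps to $\Gamma$ by the norm and the reciprocity map.

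\subsection{The Poisson transform}
Consider the rigid analytic $d$-form
\[\mathcal P(\mu_\varphi)=\int_{\mathbb P}\ \bigwedge_\sigma\frac{dw_\sigma}{w_\sigma-w_\sigma(x)}\ d\mu_\varphi(x).\]
Replacing $w_\sigma$ by another projective coordinate, finite on $\mathbb P^1(\Q_p)$, changes the corresponding factor of the kernel by a form independent of $x$. This does not change the integral. Hence $\mathcal P(\mu_\varphi)$ is holomorphic on all of $\mathcal H_p^d$, and $g^*\mathcal P(g_*\mu_\varphi)=\mathcal P(\mu_\varphi)$ for $g\in B_p^\times$. As in \cite{Te}, the iterated residue of $\mathcal P(\mu_\varphi)$ along the annuli bounding a box is, up to sign, the measure of that box. So $\mathcal P(\mu_\varphi)$ determines $\mu_\varphi$.

Let $\omega_\varphi$ be the form on $\mathcal H_p^d\times\Z^d\times G$ whose restriction to $\mathcal H_p^d\times\{(a,g)\}$ is $\epsilon(a)\mathcal P(\mu_{g\varphi})$. It is $B^\times$-invariant by (\ref{equivariance}). By (\ref{unif}) and rigid GAGA, it is an element of $\mathcal M$. The map $\varphi\mapsto\omega_\varphi$ is $G$-equivariant and non-zero. It is therefore an isomorphism onto the copy of $\pi^p$ in $\mathcal M$.

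\subsection{Interpolation in two ranges}
\begin{proposition}\label{tworanges}
Let $\varphi\in\pi^p$.
\begin{enumerate}
\item If $\xi$ is a finite order character of $\Gamma$ and $L(E/L,\xi,1)=0$, then $\mathscr L_\varphi(\xi)=0$.
\item For $m\geq1$ we have $\mathscr L_\varphi(\widehat\eta_p^{\,m})=(-1)^dP_{\eta^m}(\omega_\varphi)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Define $\phi_\xi(tx_0)=\xi(t)$ for $t\in T_p$. Then $T_p$ acts on $\phi_\xi$ by $\xi^{-1}$, so the function $\xi\cdot(\phi_\xi\otimes\varphi)$ on $T(\A_F)$ factors through (\ref{classgroup}). Its average is $\mathscr L_\varphi(\xi)$. Thus (1) follows from Waldspurger's theorem for $B$.

For (2), expand $(w-x)^{-1}=-\sum_{n\geq1}w^{n-1}x^{-n}$. By (\ref{wcoord}) we have $w_\sigma(tx_0)=\gamma_\sigma(t)^{-1}$, so
\[a_n(t_j\omega_\varphi)=(-1)^d\int_{T_p}\prod_\sigma\gamma_\sigma(t)^n\,d\mu_{t_j\varphi}(tx_0).\]
Take $n=km$, and note that $\widehat\eta_p^{\,m}(t_jt)=\eta^m(t_j)\prod_\sigma\gamma_\sigma(t)^{km}$.
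\end{proof}

\begin{corollary}\label{bridge}
If $L(E/L,\xi,1)=0$ for infinitely many finite order characters $\xi$ of $\Gamma$, then $L(E/L,\eta^m,1)=0$ for every $m\geq1$.
\end{corollary}
\begin{proof}
The Iwahori-fixed subspace $\phi_0\otimes\pi^p$ of $\pi^B$ is spanned by $\bar\Q$-valued functions. For the corresponding $\varphi$, the measure $\mathscr L_\varphi$ takes values in a finite extension of $\Q_p$. It kills infinitely many characters of $\Gamma\cong\Z_p$, so it is zero by Weierstrass preparation. Hence $P_{\eta^m}$ vanishes on a spanning set of $\pi^p$, and Proposition \ref{period} applies.
\end{proof}

\section{Serre--Tate deformation space and change of prime}\label{sec:ST}

In this section $\ell$ is an odd prime that splits in $M$, is unramified in $F$, and lies below no place of bad reduction of $E$. Put $O=\mathcal O_F\otimes\Z_\ell$, and let $N:O\to\Z_\ell$ be the norm. An ordering of the two primes of $M$ above $\ell$ gives $L_\ell=F_\ell\times F_\ell$. Choose $D_\ell\cong\mathrm M_2(F_\ell)$ so that $L_\ell$ becomes the diagonal matrices in this order. Write $U_\ell=\GL_2(O)$ and $u(b)=\bigl(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\bigr)$.

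\subsection{Construction of the measure}
The next statement is the analogue of \cite[Proposition 8.1 and Lemma 8.2]{Br} for $Sh$.

\begin{proposition}\label{ST}
For a suitable ordering, there are a character $\psi$ of $F_\ell$ of conductor $O$ and constants $\kappa_n\neq0$ with the following property. For each $\omega\in\mathcal M$ fixed by $U_\ell$ there is a bounded $\C_\ell$-valued measure $\mu^\ell_\omega$ on $O$ such that
\[a_n(u(b)\omega)=\kappa_n\int_O\psi(bx)N(x)^{n-1}\,d\mu^\ell_\omega(x)\qquad(b\in F_\ell,\ n\geq1).\]
\end{proposition}
\begin{proof}
\emph{Step 1: moduli.} Let $G^*$ be the $\Q$-group of elements of $D^\times$ with rational reduced norm. It acts on the left $D$-module $V=D$ by $g\cdot v=v\bar g$. It preserves, up to scalars, the alternating form $\mathrm{Tr}_{F/\Q}\mathrm{trd}(\theta v\bar v')$, where $\theta\in M$ is a square root of the discriminant of $M$. This form is perfect on $\Lambda=\mathrm M_2(O)\subset V_\ell$. Together with the orbit of $z$, we get a PEL datum of type C with good reduction at $\ell$. For a small prime-to-$\ell$ level, let $\mathcal S$ be its moduli scheme of polarized abelian schemes of dimension $2d$ with $D$-action. It is smooth of relative dimension $d$ over $\Z_{(\ell)}$ (\cite[Sections 5 and 8]{Ko}).

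The inclusion of groups gives an \'etale map $\mathcal S_\C\to Sh_U$, along which we pull back $\omega$. A non-zero multiple of $\omega$ then extends to $\mathcal S$ over $\mathcal O_{\C_\ell}$. For $g\in G^*(\Q_\ell)$, the abelian variety at $[z',g]$ is obtained from the one at $[z',1]$ by changing the Tate module from $\Lambda$ to $g\Lambda$.

\emph{Step 2: the formal torus.} Let $\mathcal A$ be the abelian variety at $y=[z,1]$. It has an action of $L$ commuting with $D$. By Lemma \ref{cmpoint}(3), $M$ acts on its Lie algebra through a single embedding. As $\ell$ splits in $M$, it has good ordinary reduction, and the two idempotents of $\mathcal O_M\otimes\Z_\ell$ split $\mathcal A[\ell^\infty]$ into its multiplicative and \'etale parts.

By Morita equivalence $\mathcal A[\ell^\infty]=H^2$, where $T_\ell H=Oe_1\oplus Oe_2$ is the standard representation of $U_\ell$. Choose the ordering so that $e_1$ spans the multiplicative part $H^\circ$. By Serre--Tate theory \cite{Ka}, the completion of $\mathcal S$ at the reduction of $y$ is a closed formal subscheme of
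\[\mathfrak S=\mathrm{Ext}^1_O(H^{\text{\'et}},H^\circ)\cong\widehat{\mathbb G}_m\otimes_{\Z_\ell}O.\]
Both are smooth of dimension $d$, so they are equal. The point $y$ is the origin, because $H$ is split.

\emph{Step 3: the coordinates.} Identify the character group of $\mathfrak S$ with $O$ by the trace, and write $s\mapsto s^x$ for the character $x\in O$. There are logarithmic coordinates $\lambda_\sigma$ at the origin with $s^x=\exp(\sum_\sigma\sigma(x)\lambda_\sigma)$. A norm one element of $L$ that is a unit at $\ell$ acts on $\mathcal A$ by a prime-to-$\ell$ quasi-isogeny. Its Hecke action on the neighbourhood of $y$ is the induced action on $\mathfrak S$, which is an $O$-linear group automorphism. So the $\lambda_\sigma$ are eigenvectors, and by Lemma \ref{coords} they agree with the $w_\sigma$ up to order and scalars.

Write $\omega=\Phi(s)\bigwedge d\lambda_\sigma$. The form $\bigwedge d\lambda_\sigma$ is translation invariant, and $\Phi$ has bounded coefficients by Step 1. Thus $\Phi(s)=\int_Os^x\,d\mu^\ell_\omega(x)$ for a bounded measure $\mu^\ell_\omega$. If $\zeta\in\mathfrak S$ is a torsion point, the coefficient of $(\prod\lambda_\sigma)^{n-1}$ in $\Phi(\zeta s)$ is
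\begin{equation}\label{moment}
\frac1{((n-1)!)^d}\int_O\zeta^xN(x)^{n-1}\,d\mu^\ell_\omega(x).
\end{equation}

\emph{Step 4: translations.} Let $H_s$ be the extension with parameter $s$, and suppose $\zeta^{\ell^i}=1$. Pushing out by $\ell^i$ on $H^\circ$ gives isogenies
\[H_s\longrightarrow H_{s^{\ell^i}}\longleftarrow H_{\zeta s}.\]
They yield an $O$-linear quasi-isogeny $H_s\to H_{\zeta s}$ that induces the identity on the multiplicative and \'etale parts, and hence on the special fibre. By Serre--Tate theory it comes from an $\ell$-power quasi-isogeny of the abelian schemes, respecting the $D$-action, polarization and prime-to-$\ell$ level structure. At $s=1$ it identifies $T_\ell H_\zeta$ with a lattice
\[Oe_1\oplus O(e_2+be_1)=u(b)\,T_\ell H.\]
The class of $b$ records the extension class, so $\zeta\mapsto b$ is an $O$-linear isomorphism from the torsion of $\mathfrak S$ onto $F_\ell/O$. In particular $\zeta^x=\psi(bx)$ for a fixed $\psi$ of conductor $O$.

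In characteristic zero the relative position of the two Tate modules is locally constant. By Step 1, the germ at the origin of $s\mapsto\zeta s$ is therefore the germ of $[z',1]\mapsto[z',u(b)]$. So $u(b)\omega$ has expansion $\Phi(\zeta s)\bigwedge d\lambda_\sigma$, and (\ref{moment}) proves the formula.
\end{proof}

\subsection{Propagation of vanishing}
\begin{proposition}\label{propagate}
Suppose that $\ell\equiv1\pmod r$ for a prime $r\nmid kh_M$, and let $\nu_\ell$ be as in Lemma \ref{chars}. Let $\chi$ be admissible, of type $n\geq1$, and unramified at $\ell$. If $L(E/L,\chi\eta^m,1)=0$ for all $m\geq0$, then $L(E/L,\chi\nu_\ell,1)=0$.
\end{proposition}
\begin{proof}
Let $\omega\in\pi^p$ be fixed by $U_\ell$. Let $\alpha$ be a finite order character of $O^\times$, extended by zero to $O$. Write $\alpha(x)=\sum_b\alpha^*(b)\psi(bx)$ as a finite sum over $b\in F_\ell/O$, and put $\omega_\alpha=\sum_b\alpha^*(b)u(b)\omega$.

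In the $\psi$-Kirillov model of $\pi_\ell$, the spherical vector is supported on $O$ and equals $1$ on $O^\times$. So the $\ell$-component of $\omega_\alpha$ is the function $\alpha$ itself. Let $\chi'$ be admissible of type $n'\geq1$, with $\chi'(\diag(x,1))=\alpha(x)^{-1}$ for $x\in O^\times$. The local toric functional at $\ell$ is unique up to scalars and is given by the Hecke integral, which is non-zero on this vector. Hence $P_{\chi'}=0$ if and only if $P_{\chi'}(\omega_\alpha)=0$ for all such $\omega$.

Take $T_0=T(O)\times T_0'$, where $T_0'$ is a compact open subgroup away from $\ell$ that fixes $\omega$ and lies in $\ker\chi$. The character $\nu_\ell$ has prime order and is non-trivial on $T(O)$, since $N(O^\times)=\Z_\ell^\times$. Using this and weak approximation, choose the representatives $t_j$ in $\ker\nu_\ell$ and with trivial $\ell$-component. For $\chi'=\chi\eta^m$ and for $\chi'=\chi\nu_\ell$, Proposition \ref{ST} gives
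\begin{equation}\label{elladic}
P_{\chi'}(\omega_\alpha)=\frac{\kappa_{n'}}h\sum_j\chi'(t_j)\int_{O^\times}\alpha(x)N(x)^{n'-1}\,d\mu^\ell_{t_j\omega}(x).
\end{equation}
For $\chi'=\chi\eta^m$ we have $\alpha=1$. So the hypothesis and Proposition \ref{period} give
\[\sum_j\chi(t_j)\int_{O^\times}\bigl(\eta(t_j)N(x)^k\bigr)^mN(x)^{n-1}\,d\mu^\ell_{t_j\omega}(x)=0\qquad(m\geq0).\]

Let $m$ run through $e\ell^{i!}$, or through $(r-1)e\ell^{i!}$, with $i\to\infty$. The $m$-th power in the integrand converges uniformly to
\[\nu_\ell(t_j)^{\pm1}\tau(N(x))^{\pm ek}=\tau(N(x))^{\pm ek},\]
with the upper sign for the first sequence and the lower sign for the second. By the definition of $\nu_\ell$, one of these two limits is $\alpha(x)=\nu_\ell(\diag(x,1))^{-1}$. The measures are bounded, so we may pass to the limit. By (\ref{elladic}) we obtain $P_{\chi\nu_\ell}(\omega_\alpha)=0$. Thus $P_{\chi\nu_\ell}=0$, and Proposition \ref{period} concludes the proof.
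\end{proof}

\section{Selmer groups of twists}\label{sec:selmer}

From now on we assume (A) or (B). By (mult), $E$ has no complex multiplication.

\subsection{An auxiliary field and an auxiliary prime}
Wan's theorem will be applied over a field of even degree. Choose a prime $q_0$ that splits completely in $F$ and lies below no bad place of $E$. Choose a totally positive $\delta\in F$ that is a square at every bad place of $E$, has valuation one at one prime above $q_0$, and is a unit at the other primes above $q_0$. Put $F'=F(\sqrt\delta)$ and $L'=F'M$, and let $E^\delta$ be the quadratic twist. Denote Galois closures by a tilde. The conjugates of $\delta$ are independent modulo squares in $\tilde F$, so $\Gal(\tilde F'/\tilde F)=\{\pm1\}^d$.

At the bad places of $E$ and at infinity, $E^\delta/L$ and $E/L$ have the same local root numbers. At any other place the ratio is the Hilbert symbol $(\delta,-1)$. The product formula gives
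\begin{equation}\label{twistsign}
w(E^\delta/L)=w(E/L)=(-1)^d.
\end{equation}

Let $A=\Res_{F'/\Q}E$. Choose a prime $r>\max(5,d)$, not dividing $kh_M$, with the following properties.
\begin{enumerate}
\item[(r1)] $r$ splits completely in $L'$. At each $v\mid r$ the curve $E$ has good reduction, and its Frobenius trace satisfies $a_v\not\equiv0,1\pmod r$. So $E$ is ordinary above $r$, and $A(\Q_r)[r]=0$.
\item[(r2)] $r$ is prime to the orders of all geometric component groups of $A/M$. So $H^1(I_v,T_rA)$ is torsion free for each place $v\nmid r$ of $M$, where $I_v$ is the inertia group.
\item[(r3)] The absolute Galois group of $\tilde F'M(\zeta_r)$ acts on the $r$-torsion of the conjugates of $E$ through all of $\SL_2(\F_r)^d$ in case (A), and on $E[r]$ through all of $\SL_2(\F_r)$ in case (B).
\end{enumerate}
Conditions (r2) and (r3) hold for all large $r$, the latter by \cite{Se1} and \cite{MW}. The places with $a_v\in\{0,1\}$ have density zero \cite{Se2}. By the Hasse bound, infinitely many $r$ therefore satisfy (r1). Write $r=\mathfrak r\bar{\mathfrak r}$ in $M$.

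\begin{lemma}\label{groups}
As a $G_\Q$-module, $A[r]$ is a direct sum of modules $W_i$ such that:
\begin{enumerate}
\item each $W_i$ has an equivariant perfect alternating pairing with values in $\F_r(1)$, and is absolutely irreducible over $G_M$;
\item there are $g_i\in G_{M(\zeta_r)}$ with $\dim W_i^{g_i}=1$ and $W_j^{g_i}=0$ for $j\neq i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The field $\tilde F'$ is totally real and unramified at $r$, so it is linearly disjoint from $M(\zeta_r)$. Let $u\in\SL_2(\F_r)$ be a non-trivial unipotent element, and $\varepsilon=(-1,1,\dots,1)\in\{\pm1\}^d$.

In case (A), let $W_1$ and $W_2$ be induced from the $G_F$-modules $E[r]$ and $E^\delta[r]$. Each is a sum of $d$ inequivalent absolutely irreducible $\SL_2(\F_r)^d$-modules, permuted transitively by $G_M$. This gives (1). The group $G_{\tilde FM(\zeta_r)}$ maps onto $\{\pm1\}^d\times\SL_2(\F_r)^d$. Choose $s\in\SL_2(\F_r)$ with no eigenvalue $\pm1$, and take
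\[g_1=(\varepsilon;u,s,\dots,s),\qquad g_2=(\varepsilon;-u,s,\dots,s).\]

In case (B), $G_{M(\zeta_r)}$ maps onto $(\{\pm1\}^d\rtimes S_d)\times\SL_2(\F_r)$. Let $\rho_1$ be the $(d-1)$-dimensional standard representation of $S_d$, and $\rho_2$ the signed permutation representation. Take $W_0=E[r]$, $W_1=\rho_1\otimes E[r]$ and $W_2=\rho_2\otimes E[r]$. Then (1) is clear. Let $c_m$ be a signed $m$-cycle with product of signs $-1$, acting trivially on the other coordinates. Its characteristic polynomials on $\rho_1$ and $\rho_2$ are
\[(X^m-1)(X-1)^{d-m-1}\qquad\text{and}\qquad(X^m+1)(X-1)^{d-m}.\]
So $g_0=(c_d,u)$, $g_1=(c_2,-u)$ and $g_2=(\varepsilon,-u)$ satisfy (2).
\end{proof}

\subsection{Selmer groups modulo $r$}
Let $\mathscr P$ be the set of primes $\ell=\mathfrak l\bar{\mathfrak l}$ that split in $M$, are unramified in $F'$, are of good reduction for $A$, satisfy $\ell\equiv1\pmod r$, and have $\dim A[r]^{\mathrm{Frob}_{\mathfrak l}}=1$. These primes satisfy the hypotheses of Section \ref{sec:ST}.

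Let $W$ be a sum of some of the $W_i$. The local Tate pairings on $H^1(M_v,W)$ are symmetric. Let $\ell\in\mathscr P$. If Frobenius at $\mathfrak l$ fixes no non-zero vector of $W$, then $H^1(M_{\mathfrak l},W)=0$. Otherwise it fixes a line $\F_r\mathbf w$, and $H^1(M_{\mathfrak l},W)$ is a plane with exactly two isotropic lines. One is the unramified line; we call the other \emph{transverse}. For any ramified $\beta\in H^1(M_{\mathfrak l},\F_r)$, the class $\beta\cdot\mathbf w$ is ramified and isotropic, so it spans the transverse line. The same holds at $\bar{\mathfrak l}$.

For a finite set $Q\subset\mathscr P$, let $\Sel_Q(W)\subset H^1(M,W)$ consist of the classes that are
\begin{itemize}
\item arbitrary at $\mathfrak r$ and zero at $\bar{\mathfrak r}$;
\item transverse at the places above $Q$;
\item unramified at all other places.
\end{itemize}
Complex conjugation $c$ acts on $H^1(M,W)$, and carries these local conditions to their duals.

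For a split prime $q=\mathfrak q\bar{\mathfrak q}$, put $H_q=H^1(M_{\mathfrak q},W)$ and
\[\loc_q(x)=(x_{\mathfrak q},(cx)_{\mathfrak q})\in H_q\oplus H_q.\]
Give $H_q\oplus H_q$ the symmetric form $[(a,b),(a',b')]=\langle a,b'\rangle+\langle b,a'\rangle$. Drop the conditions above $q$ in the definition of $\Sel_Q(W)$, and let $\mathcal I$ be the image of the resulting group under $\loc_q$. By Poitou--Tate duality (\cite[Theorem 2.3.4]{MR1}), $\mathcal I$ is its own orthogonal complement, that is, a Lagrangian. The Lagrangians of a split quadratic space fall into two families, so for any Lagrangians $Y,Y'$ we have
\begin{equation}\label{lagr}
\dim(\mathcal I\cap Y)-\dim(\mathcal I\cap Y')\equiv\dim Y/(Y\cap Y')\pmod2.
\end{equation}

\begin{lemma}\label{parity}
$\dim\Sel_\emptyset(W_i)$ is even for every $i$.
\end{lemma}
\begin{proof}
Let $A_0$ be $\Res_{F/\Q}E$ or $\Res_{F/\Q}E^\delta$, or, in case (B), the curve $E$ over $\Q$. By additivity it suffices to treat $W=A_0[r]$. Put $g=\dim A_0$. By (\ref{twistsign}) and the hypothesis in (B), $A_0/M$ has root number $(-1)^g$.

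The $r$-parity conjecture holds for elliptic curves over totally real fields with non-integral $j$-invariant (\cite{Ne1}, \cite{DD}). Apply it to our curve and to its quadratic twist by $M$. We find that the $r^\infty$-Selmer corank of $A_0/M$ is congruent to $g$ modulo $2$. Since $A_0(M)[r]=0$, the Cassels--Tate pairing shows that the same holds for the dimension of the classical $r$-Selmer group.

By (r2), the classical local conditions away from $r$ are the unramified ones. By (r1), $\dim H_r=2g$, and the Kummer image $H_f\subset H_r$ has dimension $g$. Apply (\ref{lagr}) at $q=r$ with $Y=H_r\oplus0$ and $Y'=H_f\oplus H_f$. The right side is $g$, so $\dim\Sel_\emptyset(W)\equiv g+g\equiv0$.
\end{proof}

\begin{proposition}\label{lower}
There is a finite set $Q\subset\mathscr P$ with $\Sel_Q(A[r])=0$.
\end{proposition}
\begin{proof}
Fix $i$. Put $W=W_i$, $g=g_i$ and $X=\Sel_Q(W)$, and suppose that $\dim X\geq2$. We shall add one or two primes to $Q$ so that $\dim X$ drops by two and the groups $\Sel_Q(W_j)$, $j\neq i$, do not change. By Lemma \ref{parity}, repeating this proves the proposition.

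Let $\mathcal K=\tilde F'M(A[r])$. By (r3), a central element of $\Gal(\mathcal K/M)$ acts on $W$ by $-1$. Hence restriction to $G_{\mathcal K}$ is injective on $H^1(M,W)$. As $W$ is absolutely irreducible, the evaluation map $G_{\mathcal K}\to\Hom(X+cX,W)$ is surjective. So every linear form $f$ on $X+cX$ has the shape
\[x\mapsto x(g'g)\in W/(g-1)W\cong\F_r\]
for some $g'\in G_{\mathcal K}$. By Chebotarev's theorem there is $\ell\in\mathscr P\setminus Q$, with Frobenius $g$ on $A[r]$, such that
\[\loc_\ell(x)=\bigl(f(x)\mathbf u,\ f(cx)\mathbf u\bigr)\qquad(x\in X),\]
where $\mathbf u$ spans the unramified line. Adding $\ell$ to $Q$ does not affect $W_j$ for $j\neq i$, since its local cohomology above $\ell$ is zero.

Let $\mathbf t$ span the transverse line, and put $Y=\F_r\mathbf u\oplus\F_r\mathbf u$ and $Y'=\F_r\mathbf t\oplus\F_r\mathbf t$. The map $\loc_\ell$ has the same kernel on $X$ and on $X'=\Sel_{Q\cup\{\ell\}}(W)$. The images are $\mathcal I\cap Y$ and $\mathcal I\cap Y'$.

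\underline{Case 1}: there is $x\in X$ such that $x$ and $cx$ are independent. Choose $x'\in X$ independent of $x$. The element $x\cdot cx'-x'\cdot cx$ of $\mathrm{Sym}^2(X+cX)$ is non-zero, because $x$ divides neither $x'$ nor $cx$. So we can choose $f$ with $f(x)f(cx')\neq f(x')f(cx)$. Then $\mathcal I=Y$ and $\mathcal I\cap Y'=0$. Thus $\dim X'=\dim X-2$.

\underline{Case 2}: there is no such $x$. Then $c$ acts on $X$ by a scalar $\varsigma=\pm1$. Choose $f\neq0$. Then $\mathcal I\cap Y$ is spanned by $(\mathbf u,\varsigma\mathbf u)$. By (\ref{lagr}), $\mathcal I\cap Y'$ is a line. It is orthogonal to $(\mathbf u,\varsigma\mathbf u)$, so it is spanned by $(\mathbf t,-\varsigma\mathbf t)$. Hence $\dim X'=\dim X$. Moreover $X'$ contains $\ker f\neq0$, on which $c=\varsigma$, and also a class $x$ with $cx\neq\varsigma x$. So Case 1 applies to $X'$.
\end{proof}

\subsection{Selmer groups in characteristic zero}
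For a character $\chi$ of positive type, we say that $E\otimes\chi$ \emph{has a Selmer class over} $L'$ if, for some choice of sign, there is a non-zero class in $H^1(L',V_rE\otimes\widehat\chi_r^{\,\pm1})$ that is unramified outside $r$ and vanishes either at all places above $\mathfrak r$ or at all places above $\bar{\mathfrak r}$. Allowing all four choices makes the notion independent of normalizations.

\begin{corollary}\label{noclass}
Let $Q$ be as in Proposition \ref{lower}, let $m$ be a positive multiple of $h_M(r-1)$, and put $\chi=\eta^m\prod_{\ell\in Q}\nu_\ell$. Then $E\otimes\chi$ has no Selmer class over $L'$.
\end{corollary}
\begin{proof}
Let $R=\Z_r[\zeta_r]$ and $\varpi=\zeta_r-1$, so that $\varpi^2\mid r$. The character $\widehat\eta_r^{\,h_M}$ takes values in $\Z_r^\times$, so $\widehat\eta_r^{\,m}\equiv1\pmod r$. Put $\vartheta=\widehat\chi_r^{\,\pm1}$, $\mathbf T=T_rA\otimes R(\vartheta)$ and $\mathbf V=\mathbf T\otimes\Q$. Then $\mathbf T/\varpi\mathbf T=A[r]$.

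Suppose that a Selmer class exists. After applying $c$, which inverts $\vartheta$, we may assume that it vanishes above $\bar{\mathfrak r}$. By Shapiro's lemma and scaling, it gives $x\in H^1(M,\mathbf T)$ with non-zero reduction $\bar x\in H^1(M,A[r])$. We check that $\bar x\in\Sel_Q(A[r])$, which is a contradiction.

At $\bar{\mathfrak r}$ the class $x$ is torsion, and $H^1(M_{\bar{\mathfrak r}},\mathbf T)$ is torsion free by (r1). So $x$ vanishes there. At a place $v$ not above $r$ or $Q$, the character $\vartheta$ is unramified. The restriction of $x$ to $I_v$ is torsion, hence zero by (r2).

At a place $\mathfrak l$ above $Q$, some inertia element acts on $\mathbf T$ by $\zeta_r$. So $H^1(M_{\mathfrak l},\mathbf V)=0$, and $H^0(M_{\mathfrak l},\mathbf V/\mathbf T)$ is killed by $\varpi$. Thus $x_{\mathfrak l}$ is represented by the coboundary of $\varpi^{-1}\tilde{\mathbf w}$, where $\tilde{\mathbf w}\in T_rA$ lifts a Frobenius-fixed vector $\mathbf w\in A[r]$. Modulo $\varpi$ this cocycle is $g\mapsto\varpi^{-1}(\vartheta(g)-1)\,\mathbf w$, which is transverse.
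\end{proof}

\section{Main theorem}\label{sec:main}

We need the following special case of \cite[Theorem 1.3]{Wan}.

\begin{cited}[Wan]
Let $F'$ be a totally real field of even degree, $L'=F'M$, and $E$ a modular elliptic curve over $F'$. Let $r$ be an odd prime that splits completely in $L'$. Assume that $E$ has good ordinary reduction above $r$ and that $E[r]$ is absolutely irreducible over $G_{L'}$. Let $\chi$ be a character of type $n\geq3$, unramified at $r$. If $L(E/L',\chi,1)=0$, then $E\otimes\chi$ has a Selmer class over $L'$.
\end{cited}

Wan's statement is for a cuspidal representation of a unitary group, unramified and ordinary above $r$, twisted by a Hecke character. To obtain the form above, transfer the representation attached to $E$ to the totally definite quaternion algebra over $F'$ that is split at all finite places. This algebra exists because $[F':\Q]$ is even. The transfer gives a representation of the associated unitary group of signature $(2,0)$, whose base change to $L'$ is attached to $E/L'$. The group is quasi-split at all finite places, which gives Wan's hypothesis (QS). His hypothesis (Irred) is our assumption on $E[r]$. His requirement that $0$ and $1$ are not Hodge--Tate weights holds since $n\geq3$. The conclusion is that the Selmer group has positive rank. In signature $(2,0)$ this group has no condition above one of $\mathfrak r,\bar{\mathfrak r}$, and the zero condition above the other.

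\begin{main}
Let $M$ be an imaginary quadratic field, $F$ a totally real field of degree $d$, and $p$ a prime that is inert in $M$ and splits completely in $F$. Let $E$ be a modular elliptic curve over $F$, with multiplicative reduction at all primes above $p$ and with $w(E/FM)=(-1)^d$. Assume one of the following:
\begin{enumerate}
\item[(A)] the $d$ Galois conjugates of $E$ are pairwise non-isogenous over $\bar\Q$;
\item[(B)] $E$ is defined over $\Q$, $w(E/M)=-1$, $d\geq2$, and the Galois closure of $F$ has group $S_d$.
\end{enumerate}
Let $M_\infty$ be the anticyclotomic $\Z_p$-extension of $M$. Then
\[L(E/FM,\xi,1)\neq0\]
for all but finitely many finite order characters $\xi$ of $\Gal(M_\infty/M)$, and the group $E(FM_\infty)$ is finitely generated.
\end{main}
\begin{proof}
Suppose that infinitely many of these values vanish. By Corollary \ref{bridge}, $L(E/L,\eta^m,1)=0$ for all $m\geq1$. Choose $F'$, $r$ and $Q=\{\ell_1,\dots,\ell_s\}$ as in Section \ref{sec:selmer}. We claim that, for $0\leq i\leq s$,
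\[L(E/L,\eta^m\nu_{\ell_1}\cdots\nu_{\ell_i},1)=0\qquad\text{for all }m\geq1.\]
We have just seen this for $i=0$. To pass from $i$ to $i+1$, apply Proposition \ref{propagate} at $\ell_{i+1}$ to each of the characters $\eta^m\nu_{\ell_1}\cdots\nu_{\ell_i}$.

Now take $m=h_M(r-1)$ and $\chi=\eta^m\prod_{\ell\in Q}\nu_\ell$. Then
\[L(E/L',\chi,1)=L(E/L,\chi,1)\,L(E^\delta/L,\chi,1)=0.\]
The curve $E$ is modular over $F'$ by quadratic base change. The other hypotheses of Wan's theorem hold by (r1) and (r3), and because $km\geq3$. So $E\otimes\chi$ has a Selmer class over $L'$. This contradicts Corollary \ref{noclass}, and proves the first assertion.

Let $\xi$ be a finite order character of $\Gal(LM_\infty/L)$. For a modular elliptic curve without complex multiplication, \cite[Theorem A]{Ne2} shows that if $L(E/L,\xi,1)\neq0$ then the $\xi^{-1}$-part of $E(LM_\infty)\otimes\C$ is zero. Hence $E(LM_\infty)\otimes\Q=E(L_0)\otimes\Q$ for some finite layer $L_0$. The torsion subgroup of $E(LM_\infty)$ is finite, by Serre's open image theorem \cite{Se1} and because $LM_\infty/L$ is abelian. Let $t$ be its order. For $P\in E(LM_\infty)$ and $g\in\Gal(LM_\infty/L_0)$, the point $gP-P$ is torsion, so $tP\in E(L_0)$. Therefore $E(LM_\infty)=E(FM_\infty)$ is finitely generated.
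\end{proof}

\begin{remark}\label{final}
\begin{enumerate}
\item The sign conditions are necessary. If (sign) fails, or if $E$ is defined over $\Q$ and $w(E/M)=+1$, then a functional equation forces $L(E/L,\xi,1)=0$ for every $\xi$ ramified at $p$.
\item In case (B), the theorem gives the non-vanishing of almost all anticyclotomic twists of $E\otimes\rho_1$ over $M$. Here $\rho_1$ is an irreducible Artin representation of dimension $d-1$, with non-solvable image when $d\geq5$.
\item Sections \ref{sec:char}--\ref{sec:ST} use neither (A), (B) nor Wan's theorem. Under the three standing assumptions alone, they show that one non-zero value $L(E/L,\eta^m\prod\nu_\ell,1)$, with $m\geq1$ and distinct primes $\ell$ as in Proposition \ref{propagate}, implies the conclusion of the Main Theorem. Hypotheses (A) and (B) supply the elements $g_i$ and the parity of each constituent $W_i$. For an arbitrary field $F$, the latter would require the parity conjecture for general Artin twists.
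\item The proof gives no bound on the exceptional characters. It does not treat root number $-1$. Nor does it treat towers at primes $p$ that split in $M$ or are of good reduction, since Proposition \ref{tworanges} depends on $p$-adic uniformization at a CM point.
\end{enumerate}
\end{remark}

\end{document}
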